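# Constant-Factor Approximation Algorithms for Buy-at-Bulk Network Design with Many Sources and Sinks

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Buy-at-bulk network design* asks for a cheapest way to route flow when the price of an edge is a concave function of its load. The problem has constant-factor approximation algorithms when there is one sink, and under a standard complexity assumption it has none when there are many commodities. Between the two lies the case of one commodity with many sources and many sinks, also known as the Gilbert–Steiner problem, for which only a logarithmic ratio was known. We give a deterministic constant-factor approximation algorithm for this case in arbitrary metrics. It outputs a single flow that is good for all concave cost functions at once.

We build on the parity correction of Kim, Shin, and An, who repair a relaxed facility location solution along a $T$-join. We correct residues modulo an arbitrary integer $m$ instead, and show that such corrections suffice to assemble the whole network. The main step is to approximate the cheapest correction within a factor independent of $m$. As a further application, we obtain a constant-factor approximation algorithm for exactly fair $k$-median with arbitrary color proportions.

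**Keywords:** buy-at-bulk network design, approximation algorithms, $T$-joins, branched transport, fair clustering

## 1 Introduction

*Economies of scale* shape most networks that carry goods or data: one thick pipe is cheaper than many thin ones. Gilbert [Gil67] formulated the resulting design problem in 1967. Its single-commodity form is studied in analysis as *branched transport*, or the *Gilbert–Steiner problem* [BCM09]. In approximation algorithms, problems of this kind are known as (uniform) *buy-at-bulk network design*.

Two versions are well understood. When all flow goes to one sink, Guha, Meyerson, and Munagala [GMM01] gave a constant ratio, and Goel and Post [GP10] found one tree that achieves a constant ratio for all concave costs simultaneously. When each source has its own prescribed destination, tree embeddings give the ratio $O(\log n)$ [AA97, FRT04]. Andrews [And04] ruled out a constant for that version unless NP has randomized quasi-polynomial-time algorithms.

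We study the version in between. In the *single-commodity buy-at-bulk problem*, every source has a given supply, every sink has a given demand, the totals agree, and any source may serve any sink. The algorithm must therefore decide who serves whom while it designs the network. Constant ratios are known for particular cost functions. Linear costs give minimum-cost flow, and a pure fixed charge gives a forest problem that contains Steiner forest and has a 2-approximation [GW95].

The closest results are two recent ones of Zhao and Xiao. They give constant ratios for facility location with one cable type and hard facility capacities [ZX26a], and with many cable types but no facility capacities [ZX26b]. Our problem has both many cable types and sinks that take limited amounts, so neither result applies. To our knowledge, the best ratio was the $O(\log n)$ given by tree embeddings, even in the *rent-or-buy case*, where load $t$ costs $\min\{t,M\}$ per unit length. (The constant ratio for multicommodity rent-or-buy [KGR02] needs the pairs as input.)

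We obtain constant ratios, first for rent-or-buy and then in general. All our algorithms are deterministic and run in polynomial time with numbers encoded in binary.

**Theorem 1.1.** *The rent-or-buy case of single-commodity buy-at-bulk has an $O(1)$-approximation algorithm.*

**Theorem 1.2.** *Single-commodity buy-at-bulk has an $O(1)$-approximation algorithm. It computes one integral flow that achieves this ratio for every nondecreasing subadditive cost function.*

Our starting point is the work of Kim, Shin, and An [KSA19] on parity-constrained facility location. They solve a relaxation and then repair its solution along a $T$-join. To bound the repair, they overlay the relaxed solution with an optimal one and show that the overlay can be completed to a $T$-join dominator.

In buy-at-bulk, the role of parity is played by the remainder modulo the size of a cable. Once all supplies and demands are multiples of that size, cables can run full and the difficulty of fixed charges disappears. We call a flow that removes all remainders modulo $m$ an *$m$-join*. A cheapest 2-join is a cheapest $T$-join, but for larger $m$ we must approximate.

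**Theorem 1.3.** *There is an absolute constant $\alpha$ such that the minimum-cost $m$-join problem, with $m$ part of the input, has an $\alpha$-approximation algorithm.*

Section 3 follows the scheme of [KSA19]. An $M$-join serves as the relaxed solution, a forest repairs it, and the overlay with an optimal flow is a fractional dominator for that forest.

Section 4 combines rent-or-buy solutions for different values of $M$. The geometric choice of layers follows [GP10]. Their layers are joined by light approximate shortest-path trees [KRY95], which need a root. We join ours by another residue correction, similar to the aggregation along a tree in [HRS04].

Section 5, which contains most of the work, proves Theorem 1.3. Small residues can either cancel against residues of the opposite sign or accumulate to a multiple of $m$. This choice recurs at every distance scale, and paying the optimum once per scale loses a logarithm. We build a hierarchy of clusters in which each edge is charged only a constant times its length in total. Inside a cluster, we show that cancellation alone is nearly optimal away from a few places where accumulation is affordable.

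That section uses the round-or-cut method [CFLP00, ASS17], a form of moat growing [GW95], and greedy ball selection as in [MP03]. Lemma 5.4 was suggested by the vortex-ball construction of Ginzburg–Landau theory [San98, Jer99].

Appendix A applies Theorem 1.3 to *exactly fair $k$-median*, in which every cluster must reproduce the color proportions of the whole input. Constant ratios were known for colors of equal size [CKLV17, BFLS20] or with additive violations [BGK+19]. For $\ell$ colors, the ratio $O(\log k)$ was known in time $n^{O(\ell)}$ [DMV22].

**Theorem 1.4.** *Exactly fair $k$-median has an $O(1)$-approximation algorithm whose ratio depends on neither the number of colors nor their proportions.*

**Future directions.** Our constants are very large, and Theorem 1.3 relies on the ellipsoid method. A combinatorial algorithm with a small ratio would be valuable. Also, unlike [ZX26a, ZX26b], we do not treat opening costs or surplus capacity. We leave open whether those results and Theorem 1.2 have a common generalization.

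## 2 Preliminaries

**Problem definition.** We are given a metric $c$ on a finite set $V$ and a vector $b\in\mathbb Z^V$ with $b(V)=0$. Let $E$ be the set of all pairs of vertices. A *flow* is a function with $f(u,v)=-f(v,u)$, and its net outflow at $v$ is $\partial f(v):=\sum_u f(v,u)$. A flow is *feasible* if $\partial f=b$. For a nondecreasing subadditive function $\varphi$ with $\varphi(0)=0$, we seek a feasible flow minimizing
$$\mathrm{cost}_\varphi(f):=\sum_{e\in E}c(e)\,\varphi(|f_e|).$$
This covers all concave costs and all catalogues of cable types. We write $\mathrm{cost}_M$ when $\varphi(t)=\min\{t,M\}$.

By subadditivity, the problem on a graph is equivalent to the problem on its metric closure. After merging vertices at distance zero and scaling, we assume that every $c(e)$ is an integer of value at least 2.

**Notation.** For a vector $z$ and a set $S$, let $z(S)$ be the sum of the entries in $S$. Let $\delta(S)$ be the set of edges with exactly one end in $S$, and let $t^+:=\max\{t,0\}$. We write $c(x):=\sum_e c(e)x_e$ for $x\in\mathbb R^E$, and $c(f):=c(|f|)$ for a flow. For $z(V)=0$, let
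$$\|z\|:=\min\{c(f):\partial f=z\}.$$
This norm is computed by minimum-cost flow. If $z\in k\mathbb Z^V$, we can find an optimal flow with values in $k\mathbb Z$.

**Additional definitions.** Let $m$ be a positive integer and let $b\in\mathbb Z^V$ be any vector with $m\mid b(V)$. An *$m$-join* for $b$ is a flow $f$ with $b-\partial f\in m\mathbb Z^V$. Its cost is $c(f)$.

An edge set $F$ *balances* $z$ if $z(C)=0$ for every component $C$ of $(V,F)$. A vector $x\ge0$ is a *dominator* for $z$ if $x(\delta(S))\ge1$ whenever $z(S)\ne0$.

**Lemma 2.1** ([GW95]). *Given $z\in\mathbb Z^V$ with $z(V)=0$, one can find in polynomial time a forest $F$ that balances $z$ and satisfies $c(F)\le2c(x)$ for every dominator $x$.*

Finally, let $(P,d)$ be a finite metric space and let $s:P\to\mathbb R_{\ge0}$ be 1-Lipschitz. The *auxiliary graph* is the complete graph on $P$ with lengths $d$, together with a vertex $o$ joined to each $p$ by an edge of length $s(p)$. For $z\in\mathbb R^P$, let $\|z\|_s$ be the minimum cost of a flow in this graph with net outflow $z(p)$ at every $p\in P$. By LP duality,
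$$\|z\|_s=\max\{\langle\pi,z\rangle:\ \pi\text{ is 1-Lipschitz on }P,\ |\pi|\le s\}.\tag{1}$$
We write $\|z\|_{p,r}$ for the case $s=(r-d(p,\cdot))^+$. This quantity is nondecreasing in $r$.

## 3 $O(1)$-Approximation for the Rent-or-Buy Case

This section and the next assume Theorem 1.3. Here $M$ is a positive integer; other values of $M$ are covered by Section 4.

A *design* is a pair $(h,F)$ in which $h\in\mathbb Z^V$ and $F$ balances $h$. Its *rent* is $R:=\|b-h\|$ and its *length* is $L: =c(F)$. Routing $b-h$ optimally and $h$ within $F$ gives a feasible flow with $\mathrm{cost}_M\le R+ML$.

**Our algorithm.** Compute an $\alpha$-approximate $M$-join $f$ for $b$, and put $h:=b-\partial f$. Obtain $F$ by applying Lemma 2.1 to $h$. The next lemma proves Theorem 1.1.

**Lemma 3.1.** *For every feasible flow $f^*$, this design satisfies $R+ML\le(3\alpha+2)\,\mathrm{cost}_M(f^*)$.*

*Proof.* Reducing every value of $f^*$ modulo $M$ towards zero gives an $M$-join of cost at most $\mathrm{cost}_M(f^*)$. Hence $R\le c(f)\le\alpha\,\mathrm{cost}_M(f^*)$.

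Overlay the two flows by setting
$$x_e:=\frac{\min\{|f^*_e|,M\}+|f_e|}{M}.$$
If $h(S)\ne0$, then $|h(S)|\ge M$. Since $h=\partial(f^*-f)$, the sum of $|f^*_e|+|f_e|$ over $\delta(S)$ is at least $M$. This remains true when terms are capped at $M$. So $x$ is a dominator for $h$, and $ML\le2Mc(x)\le2(1+\alpha)\,\mathrm{cost}_M(f^*)$. ∎

## 4 General Case

### 4.1 Our algorithm

The following lemma combines a cheap flow and a short forest into one flow that has both properties.

**Lemma 4.1.** *Suppose $F$ balances $z\in\mathbb Z^V$. We can find an integral flow $f$ with $\partial f=z$ such that $c(f)\le3\|z\|$ and the support of $f$ has length at most $3c(F)$.*

*Proof.* We may assume that $z\neq0$ and that $F$ is a forest. Put $k:=\lceil\|z\|/c(F)\rceil$. Route $z$ within $F$ and reduce each value modulo $k$. The result $f_1$ is a $k$-join for $z$, with $c(f_1)\le(k-1)c(F)\le\|z\|$.

Route $z-\partial f_1$ optimally by a flow $f_2$ with values in $k\mathbb Z$. Then $c(f_2)\le2\|z\|$, so the support of $f_2$ has length at most $2\|z\|/k\le2c(F)$. Take $f:=f_1+f_2$. ∎

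**Choosing the layers.** Let $M_{\max}$ be the least power of two that is at least $\max\{1,\sum_v|b(v)|\}$. Let $\mathcal D$ consist of the design $(0,\emptyset)$ and the designs of Section 3 for $M=1,2,4,\dots,M_{\max}$.

We select designs $(h_j,F_j)\in\mathcal D$, with rents $R_j$ and lengths $L_j$. The first is the design for $M=1$. Since the zero flow is a 1-join, $h_0=b$ and $R_0=0$. While $L_j>0$, do the following.

1. Let $\rho_j$ be the least rent of a design in $\mathcal D$ of length at most $L_j/2$.
2. Let $(h_{j+1},F_{j+1})$ have the least length among the designs in $\mathcal D$ of rent at most $2\rho_j$.
3. Obtain $f_j$ by applying Lemma 4.1 to $h_j-h_{j+1}$ and $F_j\cup F_{j+1}$.

The output is $f:=\sum_jf_j$.

### 4.2 Analysis

We have $L_{j+1}\le L_j/2$, so no design is selected twice. The last design has length zero, and hence $h=0$. Thus $f$ is feasible.

**Lemma 4.2.** *For every real $M>0$ and every design in $\mathcal D$ with rent $R$ and length $L$, we have $\mathrm{cost}_M(f)\le18(R+ML)$.*

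*Proof.* Every design shorter than $L_{j+1}$ has rent above $2\rho_j$, so $\rho_{j+1}\ge2\rho_j$. Consequently $R_j\le\rho_j$, and $\|h_j-h_{j+1}\|\le R_j+R_{j+1}\le3\rho_j$. Lemma 4.1 gives
$$\mathrm{cost}_M(f_j)\le\min\{9\rho_j,\ \tfrac92ML_j\}.$$
If $L_j\ge2L$, then $\rho_j\le R$. These layers contribute a geometric sum of at most $18R$. The values $L_j$ of the other layers sum to at most $4L$, so those layers contribute at most $18ML$. ∎

*Proof of Theorem 1.2.* Fix a feasible flow $f^*$. We claim that for each $M>0$, some design in $\mathcal D$ has $R+ML\le2(3\alpha+2)\,\mathrm{cost}_M(f^*)$.

- If $1\le M\le M_{\max}$, round $M$ up to a power of two and use Lemma 3.1.
- If $M>M_{\max}$, use $(0,\emptyset)$. After its cycles are cancelled, $f^*$ has no value above $M$, so $\|b\|\le\mathrm{cost}_M(f^*)$.
- If $M<1$, use $(h_0,F_0)$. The vector $\min\{|f^*|,M\}/M$ is a dominator for $b$, so $ML_0\le2\,\mathrm{cost}_M(f^*)$.

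By Lemma 4.2, $f$ has ratio $36(3\alpha+2)$ for every $\mathrm{cost}_M$. On the finitely many values of $|f|$ and $|f^*|$, a concave cost function agrees with its piecewise linear interpolation. That interpolation is a nonnegative combination of the functions $\min\{\cdot,M\}$, so the same ratio holds for all concave costs.

For subadditive $\varphi$, put $\hat\varphi(0):=0$ and $\hat\varphi(t):=\inf_{u>0}(1+t/u)\varphi(u)$ for $t>0$. This function is nondecreasing and concave, and $\varphi\le\hat\varphi\le2\varphi$. The ratio is therefore at most $72(3\alpha+2)$. ∎

## 5 Finding an $m$-Join

Put $y:=b/m$, so that $y(V)\in\mathbb Z$. In this section, a *join* is a flow $f$ with $y-\partial f\in\mathbb Z^V$, that is, an $m$-join divided by $m$. A linear inequality on $\mathbb R^E$ is *valid* if $|f|$ satisfies it for every join $f$.

### 5.1 Our algorithm

**Outline.** We run the ellipsoid method on a vector $x$ that stands for $|f|$, using the following procedure.

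**Lemma 5.1.** *Given a rational $x\in\mathbb R^E_{\ge0}$, we can find in polynomial time either a join of cost $O(c(x))$ or a valid inequality violated by $x$. The encoding length of the inequality is polynomial in that of the instance, independently of $x$.*

The procedure has three steps. It first builds a hierarchy of clusters from $x$. It then buys edges that make every cluster narrow. A bought edge can carry any amount for at most its length, since flow values can be reduced modulo 1. Finally, within each cluster it corrects the residues of the children by a minimum-cost flow.

**Construction of the clusters.** Let $\tau_i:=16^i$ and $\eta:=2^{-16}$. Let $I$ be the least integer with $\tau_I\ge\max_ec(e)$. There are phases $0,\dots,I$, and phase $i$ starts with a partition $\mathcal P_i$ of $V$ into *clusters*.

The partition $\mathcal P_0$ consists of singletons, whose *scale* is $a(\cdot):=0$. A cluster formed in phase $i$ has scale $\tau_i$. For an edge $e$ between distinct clusters $A,B\in\mathcal P_i$, let
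$$\lambda_i(e):=c(e)+a(A)+a(B).$$
Let $d_i$ be the shortest-path metric on $\mathcal P_i$ under $\lambda_i$. A cluster $A\in\mathcal P_i$ is *dense* in phase $i$ if
$$\mu_i(A):=\sum_{B:\,d_i(A,B)<\tau_i}\ \sum_{e\in\delta(B)}x_e\min\{\lambda_i(e),\tau_i\}\ \ge\ \eta\tau_{i-1}.$$

We also keep a growing set of *marked* edges, initially empty. The components of $V$ under the marked edges are called *zones*. A phase $i<I$ proceeds as follows.

1. Let $g_i(v)$ be the shortest-path distance from $v$ to the union of the dense clusters, where marked edges have length zero and the others have length $c$. If no cluster is dense, then $g_i=\infty$.
2. Choose $\theta_i\in[\tau_i,2\tau_i]$ to minimize the total $x$-value of the edges $uv$ with $c(uv)\le\tau_i$ and $g_i(u)\le\theta_i<g_i(v)$.
3. Mark every edge $uv$ for which $c(uv)$, $g_i(u)$, and $g_i(v)$ are all at most $6\tau_i$. Call a resulting zone *active* if it contains a dense cluster.
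4. For each active zone $Z$, form the cluster $\{v\in Z:g_i(v)\le\theta_i\}$.

A new cluster *absorbs* the clusters of $\mathcal P_i$ that it contains, and these are its *children*. It counts as new even if it has only one child. Clusters that are not absorbed pass unchanged to $\mathcal P_{i+1}$. Phase $I$ simply forms the cluster $V$, with children $\mathcal P_I$.

**Observation 5.2.**

1. *Each cluster lies in one zone. Hence, for $i\le k<I$, the function $g_k$ is constant on each cluster of $\mathcal P_i$ and, when finite, is 1-Lipschitz with respect to $d_i$.*
2. *After phase $i<I$, a vertex $v$ lies in an active zone exactly when $g_i(v)\le6\tau_i$. The other zones are unchanged. A cluster is absorbed exactly when $g_i\le\theta_i$ on it.*

*Proof.* The first part holds because zones only grow and $\lambda_i\ge c$. If $g_i(v)\le6\tau_i$, then after Step 3 a shortest path from $v$ to a dense cluster is entirely marked. No marked edge leaves the set $\{g_i\le6\tau_i\}$. ∎

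**Buying edges.** For $H\subseteq E$, let $c_H$ be the shortest-path distance when the edges of $H$ have length zero. The next lemma is proved in Section 5.3.

**Lemma 5.3.** *We can find $H\subseteq E$ with $c(H)=O(c(x))$ such that every cluster $A$ has $c_H$-diameter at most $64a(A)$.*

Fix a vertex $u_A$ in each cluster $A$. Applying the lemma along a shortest path gives
$$c_H(u_B,u_{B'})\le64\,d_i(B,B')\qquad\text{for }B,B'\in\mathcal P_i.\tag{2}$$

**Residue correction.** Consider a cluster $A$ formed in phase $i$. Let $P$ be its set of children, with the metric $d_i$. For $B\in P$, let $\hat y(B)\in[-\frac12,\frac12]$ be $y(B)$ minus a nearest integer, and let
$$N(B,r):=\{B'\in P:d_i(B,B')<r\}.$$
For an edge $e$ leaving a child, put $\lambda^A(e):=\infty$ if $e$ also leaves $A$, and $\lambda^A(e):=\lambda_i(e)$ otherwise. For $Q\subseteq P$, define the linear functions
$$w_r(Q;x):=\sum_{B\in Q}\sum_{e\in\delta(B)}x_e\min\{\lambda^A(e),r\},\qquad w^A(x):=w_{\tau_i}(P;x).$$

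A *pair* is a tuple $(B,r)$ with $B\in P$ and $r\in\{1,2,4,\dots,\tau_i\}$. It is *rich* if $w_{\tau_i}(N(B,r);x)\ge\eta\tau_{i-1}$, and *heavy* if $\|\hat y\|_{B,r}>r/192$. We process $A$ in four steps.

- **(C1)** Scan the rich pairs by nondecreasing $r$. Select a pair if $N(B,r)$ is disjoint from the balls selected earlier. Let $W$ be the set of centers of the selected balls. For each $B\in W$, add to $H$ a $c_H$-shortest path from $u_B$ to $u_A$. Put $t(B):=\min\{\tau_i,\,d_i(B,W)/2\}$, where $d_i(B,\emptyset)=\infty$. Call a pair $(B,r)$ *admissible* if $r\le t(B)$.
- **(C2)** If some admissible pair is heavy, take one with the least $r$. Stop and return the inequality $w_r(N(B,r);\cdot)\ge3\eta r$.
- **(C3)** If $\|\hat y\|_{t/6}>9w^A(x)$, stop and return the inequality $9w^A(\cdot)\ge\|\hat y\|_{t/6}$.
- **(C4)** Otherwise, compute a flow attaining $\|\hat y\|_{t/6}$ in the auxiliary graph. Replace each $B\in P$ by $u_B$, and $o$ by $u_A$, to get a flow $f_A$ on $V$.

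If no cluster returns an inequality, we add up the flows $f_A$ and reroute each edge along a $c_H$-shortest path. We then reduce the values on $H$ modulo 1 to $[-\frac12,\frac12]$ and return the result.

### 5.2 Analysis of the residue correction

We show that every returned inequality is valid and is violated by $x$. Validity rests on the following lemma: if a vector is cheap to dispose of within every ball, then the origin is nearly its closest lattice point. The proof is in Section 5.4.

**Lemma 5.4.** *Let $(P,d)$ and $s$ be as in (1), and let $z\in\mathbb R^P$. Suppose $\|z\|_{p,r}\le r/96$ for all $p\in P$ and $0<r\le3s(p)$. Then $\|z\|_s\le9\|z-h\|_s$ for every $h\in\mathbb Z^P$.*

Fix a cluster $A$ formed in phase $i$, with the notation above. The function $t$ is $\frac12$-Lipschitz. Since distinct clusters are at distance at least 2, each value of $t$ is either zero or at least 1.

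**Lemma 5.5.** *The inequalities returned in (C2) and (C3) are valid.*

*Proof.* Let $f$ be a join. We first prove the following claim. Let $r\ge2$, and suppose no admissible pair of radius less than $r$ is heavy. Let $s\ge0$ be 1-Lipschitz and supported on $Q\subseteq P$, with $s\le\min\{t/6,r/12\}$. Then
$$\|\hat y\|_s\le9\,w_r(Q;|f|).\tag{3}$$

We check the hypothesis of Lemma 5.4. Let $0<\rho\le3s(B)$, and let $r'$ be the least power of two that is at least $\max\{\rho,1\}$. Then $r'\le\max\{2\rho,1\}\le\min\{t(B),r/2\}$. So $(B,r')$ is admissible and is not heavy. If $\rho\ge1$, then $\|\hat y\|_{B,\rho}\le r'/192\le\rho/96$. If $\rho<1$, then $\|\hat y\|_{B,\rho}=\rho|\hat y(B)|=\rho\|\hat y\|_{B,1}\le\rho/192$.

The net outflow of $f$ from each $B\in P$ equals $\hat y(B)-h(B)$ for some integer $h(B)$. Take $\pi$ as in (1), and view it as a function on $V$ that is constant on each child and zero outside $A$. It changes only across edges that leave a member of $Q$, and across such an edge by at most $\min\{\lambda^A(e),r\}$. Hence $\|\hat y-h\|_s\le w_r(Q;|f|)$, and Lemma 5.4 gives (3).

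Now let $(B,r)$ be the pair chosen in (C2). If $r=1$, then
$$w_1(N(B,1);|f|)=|f|(\delta(B))\ge|\hat y(B)|>1/192>3\eta.$$
If $r\ge2$, take $s:=(r-d_i(B,\cdot))^+/12$. Since $t\ge r-d_i(B,\cdot)/2$ and $r$ is minimal, the claim applies. Therefore
$$r/192<\|\hat y\|_{B,r}\le12\|\hat y\|_s\le108\,w_r(N(B,r);|f|).$$
The inequality is valid because $3\eta<1/(192\cdot108)$.

In (C3), no admissible pair is heavy, so we can use the claim with $r=2\tau_i$ and $s=t/6$. Here $\pi$ changes by at most $\tau_i/3$ across any edge. The proof of (3) thus gives the bound $9w_{\tau_i}(P;|f|)=9w^A(|f|)$. ∎

The inequality in (C3) is violated by definition. For (C2), we need to know that balls which earlier phases left alone still carry little of $x$.

**Lemma 5.6.** *Every admissible pair $(B,r)$ satisfies $w_r(N(B,r);x)<3\eta r$.*

*Proof.* Let $Q:=N(B,r)$. The ball of a rich pair meets a selected ball of no larger radius, which gives $d_i(B,W)<2r$. So an admissible pair is not rich:
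$$w_{\tau_i}(Q;x)<\eta\tau_{i-1}.\tag{4}$$
This proves the lemma when $r\ge\tau_{i-1}$. Otherwise, choose $j$ with $\tau_{j-1}\le r<\tau_j$, so that $1\le j\le i-1$.

The sum $w_r(Q;x)$ has a term for each $(B',e)$ with $B'\in Q$ and $e\in\delta(B')$. Call a term *long* if $\lambda^A(e)\ge\tau_{i-1}$. By (4), the long terms have total $x$-value below $\eta$, so they contribute less than $\eta r$. Every other term has $\lambda^A(e)=\lambda_i(e)$.

*Case 1: $B$ was formed in a phase $k\ge j$.* Then $a(B)>r$, so $Q=\{B\}$. If $k=i-1$, all terms are long. Otherwise $B$ was not dense in phase $k+1$. Hence $\tau_k\,x(\delta(B))\le\mu_{k+1}(B)<\eta\tau_k$, and $w_r(Q;x)<\eta r$.

*Case 2: $B\in\mathcal P_j$.* A path from $B$ of $\lambda_i$-length below $r$ visits only clusters of scale below $\tau_j$. These clusters belong to $\mathcal P_k$ for all $j\le k\le i$. So for all such $k$, the members of $Q$ are at $d_k$-distance below $r$ from $B$. Moreover, $B$ was dense in none of the phases $j,\dots,i-1$.

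Call a term *stretched* if $\lambda_j(e)<r$ and $\lambda_i(e)>\lambda_j(e)$. A term that is neither long nor stretched has $\min\{\lambda^A(e),r\}=\min\{\lambda_j(e),r\}$. Such terms contribute at most $\mu_j(B)<\eta\tau_{j-1}\le\eta r$.

In a stretched term, the end of $e$ outside $B'$ was absorbed in one of the phases $j,\dots,i-1$. Let $k$ be the earliest such phase over all stretched terms. Let $U$ be the set of clusters of $\mathcal P_j$ at $d_j$-distance below $2r$ from $B$. It covers both ends of every stretched edge. Some member of $U$ has $g_k\le2\tau_k$, so all members have $g_k\le2\tau_k+4r\le6\tau_k$.

Shortest $d_j$-paths from $B$ to the members of $U$ stay in $U$ and use edges of length below $2r$. Thus all of $U$ lies in one zone after phase $k$. A later phase absorbs all of this zone or none of it, and $B$ survives until phase $i$. So the outer end of every stretched edge was absorbed in phase $k$ itself, and $\lambda_{k+1}(e)\ge\tau_k$.

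If $k=i-1$, the stretched terms are long. Otherwise their total $x$-value is at most $\mu_{k+1}(B)/\tau_k<\eta$, and they contribute less than $\eta r$. The three contributions sum to less than $3\eta r$. ∎

### 5.3 Bounding the cost

Below, $\sum_A$ ranges over the clusters formed in all phases.

**Lemma 5.7.** *We have $\sum_Aa(A)\,x(\delta(A))\le4c(x)$ and $\sum_Aw^A(x)\le14c(x)$.*

*Proof.* Let $\chi(e)$ be the sum of $a(A)$ over the clusters $A$ with $e\in\delta(A)$. The phases with $\tau_i<c(e)$ add at most $2\tau_i$ each to $\chi(e)$, and so at most $3c(e)$ in total.

Suppose $c(uv)\le\tau_i$, and a cluster formed in phase $i$ contains $u$ but not $v$. Then $g_i(v)\le3\tau_i$, so $uv$ is marked after Step 3. It follows that $g_i(u)\le\theta_i<g_i(v)$, and so the edge is counted in Step 2.

An edge that Step 2 counts for some threshold in $[\tau_i,2\tau_i]$ is unmarked before the phase and marked after it. A uniformly random threshold counts it with probability at most $c(e)/\tau_i$. Hence $\tau_i$ times the minimum in Step 2 is at most the sum of $c(e)x_e$ over the edges newly marked in phase $i$. Each edge is newly marked only once. This gives $\sum_e\chi(e)x_e\le4c(x)$, which is the first bound.

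For the second bound, consider the coefficient of $x_e$ in $w^A$. It equals $a(A)$ if $e$ leaves $A$. It is at most $2(c(e)+\chi(e))$ if $A$ is the first cluster to contain both ends of $e$. Otherwise it is zero. These coefficients sum to at most $2c(e)+3\chi(e)$. ∎

*Proof of Lemma 5.3.* For $i<I$, let $\mathcal N_i$ be a maximal set of dense clusters at pairwise $d_i$-distance at least $2\tau_i$. Their open balls of radius $\tau_i$ are disjoint and are absorbed in phase $i$. So $\eta\tau_{i-1}|\mathcal N_i|$ is at most the sum of $w^A(x)$ over the clusters formed in phase $i$. By Lemma 5.7,
$$\Gamma:=\sum_{i<I}\tau_i|\mathcal N_i|\le224\,c(x)/\eta.$$
Each dense cluster is at $d_i$-distance below $2\tau_i$ from a member of $\mathcal N_i$, and Step 3 puts the two in one zone. Thus every active zone contains a member of $\mathcal N_i$.

Give the initial zones *rank* zero, and give each active zone of phase $i$ rank $\tau_i$. The ranks ever assigned sum to at most $\Gamma$. We build $H$ phase by phase so that each zone has $c_H$-diameter at most 64 times its rank. This suffices, since the last cluster $V$ has diameter at most $\tau_I$.

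Let $Z$ be an active zone of phase $i$, and write $\tau:=\tau_i$. Take a maximal set $Y\subseteq Z$ with pairwise $c_H$-distances above $32\tau$. The zone is connected by marked edges of length at most $6\tau$. Hence $Y$ has a spanning tree whose edges have $c_H$-length at most $70\tau$. Add the corresponding shortest paths to $H$. This costs at most $70\tau|Y|$ and reduces the diameter of $Z$ to at most $64\tau$.

It remains to bound $|Y|$, using the distances before this purchase. The zone $Z$ is a union of old zones, each of diameter at most $4\tau$. For $v\in Y$, there is a sequence of distinct old zones in $Z$ that leads from $v$ to a member of $\mathcal N_i$, and whose connecting edges have total length at most $6\tau+2\tau$.

If all these old zones lie within distance $16\tau$ of $v$, then so does that member of $\mathcal N_i$. Otherwise, consider the first old zone that does not. The old zones before it have total diameter above $16\tau-8\tau-4\tau=4\tau$, and hence total rank above $\tau/16$.

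The balls of radius $16\tau$ around the points of $Y$ are disjoint. So $\tau|Y|$ is at most $\tau$ times the number of members of $\mathcal N_i$ in $Z$, plus 16 times the total rank of the old zones in $Z$. Each assigned rank is charged at most once. Therefore $c(H)\le70\cdot17\,\Gamma=O(c(x))$. ∎

*Proof of Lemma 5.1.* There are polynomially many phases, clusters, and pairs, and each step takes polynomial time. By Lemmas 5.5 and 5.6, any returned inequality is valid and is violated by $x$. Its coefficients are integers of size $O(\tau_I)$. Its right-hand side is either $3\eta r$ or the value of a minimum-cost flow problem whose data have size polynomial in the instance.

Suppose a flow is returned. Modulo $\mathbb Z^V$,
$$\partial f_A\equiv\sum_{B\text{ child of }A}y(B)\mathbf 1_{u_B}-y(A)\mathbf 1_{u_A}.$$
The sum over $A$ telescopes to $y-y(V)\mathbf 1_{u_V}\equiv y$. Rerouting and reducing modulo 1 preserve this congruence, so the output is a join.

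The balls selected in (C1) are disjoint and rich, so $\eta\tau_{i-1}|W|\le w^A(x)$. Each path added there costs at most $64\tau_i$. By Lemma 5.7, the final set $H$ still has $c(H)=O(c(x))$.

After (C1), Lemma 5.3 and (2) give $c_H(u_B,u_A)\le128\,t(B)$. Together with (2), this bounds the $c_H$-cost of $f_A$ by
$$768\|\hat y\|_{t/6}\le6912\,w^A(x).$$
The output therefore costs at most $c(H)/2+6912\cdot14\,c(x)=O(c(x))$. ∎

*Proof of Theorem 1.3.* For a budget $\beta$, consider the polyhedron given by $x\ge0$, $c(x)\le\beta$, and all inequalities that Lemma 5.1 can return. These inequalities have polynomial encoding length. If the ellipsoid method receives a violated inequality at every query, it concludes in polynomial time that the polyhedron is empty [GLS88]. So we either obtain a join of cost $O(\beta)$ or learn that every join costs more than $\beta$.

By flow integrality, the optimal cost is a multiple of $1/m$. Routing modulo 1 on a spanning tree shows that it is at most $|V|\tau_I$. Binary search over the multiples of $1/m$ thus finds a successful budget that does not exceed the optimum. ∎

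### 5.4 Deferred proof

*Proof of Lemma 5.4.* Split an optimal function in (1) into its positive and negative parts. One of them is a 1-Lipschitz function $\pi$ with $0\le\pi\le s$ and $|\langle\pi,z\rangle|\ge\|z\|_s/2$. Put $\pi(o):=0$. We will write $\pi$ as a function orthogonal to $h$ plus functions supported on balls of small total radius.

Let $F$ be the support of an integral flow attaining $\|h\|_s$ in the auxiliary graph. Its length is at most $\|h\|_s$, and $h$ sums to zero on every component of $F$ that avoids $o$. Let $D$ be the shortest-path distance in the auxiliary graph when the edges of $F$ have length zero. Define
$$\pi'(p):=\min_{q\in P\cup\{o\}}\big[\pi(q)+2D(p,q)\big].$$
Then $0\le\pi'\le\pi$, and $\pi'$ is 2-Lipschitz and constant on each component of $F$. Hence $\langle\pi',h\rangle=0$, and
$$|\langle\pi',z\rangle|\le2\|z-h\|_s.\tag{5}$$

The remainder $\psi:=\pi-\pi'$ is nonnegative and 3-Lipschitz. For $p$ with $\psi(p)>0$, let $q$ attain the minimum above, and put
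$$\rho(p):=\pi(p)-\pi(q)=\psi(p)+2D(p,q).$$
Then $\psi(p)\le\rho(p)\le s(p)$.

Regard the edges as line segments, and take a simple $D$-shortest path from $p$ to $q$. Its full length is at least $\rho(p)$, because $\pi$ is 1-Lipschitz. Its length outside $F$ is below $\rho(p)/2$. So its half-open initial piece $J_p$ of length $\rho(p)$ has at least half of its length in $F$. This piece avoids $o$, since every path from $p$ to $o$ has length at least $s(p)$. Consequently, $J_p$ and $J_{p'}$ can meet only if $d(p,p')<\rho(p)+\rho(p')$.

Choose points $p_1,p_2,\dots$ greedily, and write $\rho_j:=\rho(p_j)$. The point $p_j$ maximizes $\rho$ among the points $p$ with $\psi(p)>0$ and $d(p,p_l)>2\rho_l$ for all $l<j$. Stop when there is no such point. The pieces $J_{p_j}$ are disjoint, so
$$\sum_j\rho_j\le2\|h\|_s.$$

Put $\psi_0:=\psi$ and
$$\psi_j:=\min\{\psi_{j-1},\,(d(p_j,\cdot)-2\rho_j)^+\}.$$
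Each $\psi_j$ is 3-Lipschitz, and the last one is zero. The function $\psi_{j-1}$ is positive only at points that were eligible when $p_j$ was chosen, so $\psi_{j-1}\le\rho_j$. It follows that
$$\psi_{j-1}-\psi_j=\big(\psi_{j-1}-(d(p_j,\cdot)-2\rho_j)^+\big)^+$$
is 4-Lipschitz and lies between $0$ and $(3\rho_j-d(p_j,\cdot))^+$. Since $3\rho_j\le3s(p_j)$, the hypothesis gives
$$|\langle\psi,z\rangle|\le\sum_j4\|z\|_{p_j,3\rho_j}\le\sum_j\frac{\rho_j}{8}\le\frac{\|h\|_s}{4}.$$
Combining this with (5) and the triangle inequality,
$$\tfrac12\|z\|_s\le2\|z-h\|_s+\tfrac14\big(\|z\|_s+\|z-h\|_s\big).$$
This rearranges to $\|z\|_s\le9\|z-h\|_s$. ∎

## A Exactly Fair $k$-Median

### A.1 Preliminaries

We are given colored clients and candidate centers in a metric space $V$. We must open at most $k$ centers and assign every client to one of them, so that each cluster has the color proportions of the whole input. The goal is to minimize the total assignment distance.

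Let $b^j\in\mathbb Z^V_{\ge0}$ count the clients of color $j$. Let $G$ be the greatest common divisor of the numbers $b^j(V)$, and put $m_j:=b^j(V)/G$. A cluster is fair exactly when its color counts form an integer multiple of $(m_j)_j$.

A solution is therefore described by a vector $q\in\mathbb Z^V_{\ge0}$ with $q(V)=G$ that is supported on at most $k$ candidates. Its best assignment is found by minimum-cost flow and costs $\sum_j\|b^j-m_jq\|$.

### A.2 Our algorithm

As in [BFLS20], we try each color $j$ as a guide and keep the best result.

1. Compute an $\alpha$-approximate $m_j$-join $f$ for $b^j$, and put $h:=(b^j-\partial f)/m_j$.
2. Find a cheapest integral shipment of all of $(-h)^+$ into the capacities $h^+$. Let $h'\ge0$ be the unused capacity.
3. Run the 6-approximation algorithm for ordinary $k$-median [JV01] on the multiset $h'$. Let $q$ be its vector of cluster sizes.

### A.3 Analysis

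*Proof of Theorem 1.4.* Let $q^*$ be optimal and put $e_j:=\|b^j/m_j-q^*\|$. The optimal cost is $\sum_jm_je_j$. Consider the color $j$ with the least $e_j$.

An optimal flow for $b^j-m_jq^*$ is an $m_j$-join, so $\|b^j/m_j-h\|\le\alpha e_j$. Thus $b^j/m_j+(-h)^+$ can be shipped onto $h^+$ at cost at most $\alpha e_j$. By flow integrality, the shipment in Step 2 costs no more than this. Hence $\|h-h'\|\le\alpha e_j$, and $\|h'-q^*\|\le(2\alpha+1)e_j$.

The vector $q^*$ gives a $k$-median solution for $h'$, so $\|q-h'\|\le6\|h'-q^*\|$. It follows that $\|q-q^*\|\le7(2\alpha+1)e_j$. The cost of $q$ is therefore at most
$$\sum_lm_l\big(e_l+\|q-q^*\|\big)\le(14\alpha+8)\sum_lm_le_l.\qquad∎$$
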